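# Holomorphic Anosov diffeomorphisms of compact Kähler manifolds are affine

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ghys's conjecture on holomorphic Anosov diffeomorphisms for compact Kähler manifolds of every dimension. We assume neither transitivity nor any regularity of the stable and unstable foliations.

## 1. Introduction

An automorphism $f$ of a compact connected complex manifold $X$ is *Anosov* if there is a continuous invariant splitting $TX=E^s\oplus E^u$ with $E^s$ uniformly contracted and $E^u$ uniformly expanded. Ghys [Gh] conjectured that $f$ is then holomorphically conjugate to an affine automorphism of a complex infra-nilmanifold. The best previous results known to me are these.

* Ghys [Gh] proved the conjecture for surfaces.
* Cantat [Can] proved it for projective $X$, assuming that both $E^s$ and $E^u$ are holomorphic, or that one of them has rank one.
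* J. Zhang [Z1] proved it for all $X$ when one of the two bundles has rank one, and hence in dimension three. In [Z2] he proved it when $f$ is bi-Lipschitz conjugate to an affine model.

These results leave open even the case of projective fourfolds. The main obstacle is that $E^s$ and $E^u$ are a priori only Hölder continuous. On non-Kähler manifolds they can fail to be holomorphic [Z1].

**Theorem.** *Let $f$ be a holomorphic Anosov diffeomorphism of a compact connected Kähler manifold $X$. Then $X$ has a finite étale cover by a complex torus, to which $f$ lifts as an affine automorphism with no eigenvalue of modulus one.*

In particular, $E^s$ and $E^u$ are holomorphic and $f$ preserves a volume form. For non-projective $X$, the last section uses the uniruledness theorem in Ou's preprint [Ou]. The projective case does not need it.

The starting point is an idea of Cantat and Favre [CF, §3.1]: a canonical class that is both invariant and pseudoeffective is forced to degenerate by the expansion of the dynamics. Proposition 3 is its Anosov version, and it reduces the theorem to excluding rationally connected, Calabi–Yau and hyperkähler manifolds. Cantat and Favre are given an invariant holomorphic foliation, whereas we must construct one. We obtain it from the Green current (§§5–8), and then show that its conormal determinant is pseudoeffective (§9). This is impossible on those three types of manifolds.

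## 2. Conventions and standard facts

Let $n=\dim X>0$, and let $s,u\ge1$ be the ranks of $E^s,E^u$. Fix a Kähler form $\omega$ and put
$$\omega_m=(f^m)^*\omega,\qquad a_m=\int_X\omega_m^u\wedge\omega^s=\int_X\omega^u\wedge\omega_{-m}^s .$$
The constants $c,C>0$, $\theta\in(0,1)$ and $\Lambda\gg1$ may change from line to line. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A *transversal* is a $u$-dimensional complex submanifold transverse to $E^s$.

We use the following standard facts of hyperbolic dynamics [Bo, KH].

**(A1)** For $m\ge0$ we have $\omega_m\le C\theta^m\omega$ on $E^s$ and $\omega\le C\theta^m\omega_m$ on $E^u$. Moreover,
$$\omega\le C\theta^m(\omega_m+\omega_{-m}),\qquad \omega_m^i\wedge\omega^{n-i}\le C\theta^m\,\omega_m^u\wedge\omega^s\quad(i\ne u).$$
The symmetric statements hold for $f^{-1}$.

**(A2)** Each point is the centre of an adapted holomorphic chart $(z,t)\in\mathbb B^s\times\mathbb B^u$ in which $\{z=0\}$ is its local unstable manifold. These charts extend to larger balls with uniform bounds. Stable and unstable plaques are holomorphic graphs of small slope, over $z$ and $t$ respectively, and vary continuously.

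**(A3)** Let $h:P\to P'$ be a stable holonomy from an unstable plaque to a transversal. In the chart at $f^m(x)$, the piece of $f^m(P')$ through $f^mh(x)$ is a holomorphic graph $z=O(\theta^m)$, locally uniformly in $x\in P$.

Likewise, using the charts at $f^{\mp m}(x)$, the map $(z\circ f^{-m},t\circ f^m)$ identifies a neighbourhood of $x$ with $\mathbb B^s\times\mathbb B^u$. We call this neighbourhood a *Bowen box*. There $f^m$ reads $(O(\theta^m),t)$ and $f^{-m}$ reads $(z,O(\theta^m))$. Thus $\omega_m+\omega_{-m}$ is uniformly equivalent to the Euclidean metric of the box.

**(A4)** Stable holonomies between unstable plaques are absolutely continuous. Their Jacobians tend uniformly to $1$ as the plaques approach each other.

**(A5)** Suppose that $f$ is transitive. Then the periodic points, and every stable or unstable leaf, are dense. For any unstable plaque $P$, the plaques contained in the sets $f^m(P)$, $m\ge0$, are dense among all unstable plaques. Lebesgue almost every point of $P$ has a dense forward orbit.

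We also use one fact from pluripotential theory. If $\psi\le0$ is quasi-plurisubharmonic, then $e^{-\varepsilon\psi}$ is integrable for some $\varepsilon>0$. Jensen's inequality therefore gives
$$\int\psi\circ f^j\,d\mu\ \ge\ -C'j\tag{1}$$
for $j\geq 1$ and every probability measure $\mu$ with density at most $C^j$.

## 3. A positivity lemma and transitivity

The first lemma adapts the method of Lamari, Chiose, Xiao and Popovici (see [Po]).

**Lemma 1.** *Let $\alpha$ be a Kähler form, $1\le p\le n$, and*
$$0<\tau<\tau_0:=\frac{\int\alpha^n}{\binom np\int\alpha^{n-p}\wedge\omega^p}.$$
*Let $B$ be relatively compact in a chart. For all large $j$ there is a smooth function $\varphi_j$ on $B$, with $|\varphi_j|\le Cj$, such that $\Omega_j=(f^j)^*\alpha+dd^c\varphi_j$ is semipositive and $\Omega_j^p\ge\tau\,\omega_j^p$ on every complex $p$-plane.*

*Proof.* Let $\mathcal C_x$ be the set of semipositive $(1,1)$-forms $\Omega$ at $x$ with $\Omega^p\ge\tau_0\omega^p$ on every $p$-plane. It is closed, convex by the concavity of $\det^{1/p}$, and stable under adding semipositive forms. Let $\mathcal K$ be the weak closure of the set of smooth sections of $\mathcal C$. Let $\mathcal L$ be the affine space of closed real $(1,1)$-currents in the class $[\alpha]$. We claim that $\mathcal K$ meets $\mathcal L$.

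Suppose not. The functional $\int\,\cdot\wedge\omega^{n-1}$ is constant on $\mathcal L$ and has compact sublevel sets in $\mathcal K$, so $\mathcal K-\mathcal L$ is closed. Hahn–Banach gives a smooth $dd^c$-closed $(n-1,n-1)$-form $\Xi$ with
$$\inf_{\Theta\in\mathcal K}\int\Theta\wedge\Xi>\int\alpha\wedge\Xi .$$
Necessarily $\Xi\ge0$. Adding $\varepsilon\omega^{n-1}$, we may assume $\Xi>0$. By a partition of unity, the left side is the integral of the continuous volume form $\inf_{\Omega\in\mathcal C_x}\Omega\wedge\Xi$. Choose a smooth volume form $\delta$ below this one with $\int\delta>\int\alpha\wedge\Xi$.

Yau's theorem gives a Kähler form $\Omega\in[\alpha]$ with $\Omega^n$ a constant multiple of $\delta$. Let $\kappa$ be the product of its $p$ smallest eigenvalues with respect to $\omega$. Then $(\tau_0/\kappa)^{1/p}\Omega$ lies in $\mathcal C$, and we have
$$\Omega\wedge\Xi\ge(\kappa/\tau_0)^{1/p}\delta,\qquad \kappa^{-1}\Omega^n\le\tbinom np\Omega^{n-p}\wedge\omega^p .$$
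By the second inequality, the $\delta$-mean of $1/\kappa$ is at most $1/\tau_0$. The first inequality and Jensen's inequality then give $\int\alpha\wedge\Xi=\int\Omega\wedge\Xi\ge\int\delta$, a contradiction.

So there is $\alpha+dd^c\psi\in\mathcal K$ with $\psi\le0$. Convolve $\psi\circ f^j$ in the chart at radius $\Lambda^{-j}$. By (1), the result is $O(j)$. For $\Lambda$ large, $\omega_j$ and $(f^j)^*\alpha$ vary by factors $1+o(1)$ on balls of this radius. By convexity of $\mathcal C$, the convolution multiplied by a constant $1-o(1)$ is the required $\varphi_j$. ∎

**Proposition 2.** *The map $f$ is transitive.*

*Proof.* Apply Lemma 1 with $p=u$ and $\alpha=\omega_1+\omega_{-M}$. By (A1),
$$\tau_0\ge(1+C\theta^M)^{-1}a_{M+1}/a_M,$$
with $C$ independent of $M$.

Take an unstable plaque $\mathbb B^u$ in an attractor $\mathcal A$ of Smale's spectral decomposition, and put $v_j(r)=\int_{|t|<r}\omega_j^u$. For $\frac12\le r\le\frac34$ and suitable constants depending on $M$, the function
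$$\max\{\varphi_j,\ C'j^3(|t|^2-r^2)-C''j\}$$
equals $\varphi_j$ on $|t|<r$ and equals the second entry near $|t|=r+j^{-2}$. It is $(f^j)^*\alpha$-plurisubharmonic. Stokes' theorem and (A1) give, for large $j$,
$$\tau v_j(r)\le\int_{|t|<r+j^{-2}}\big((f^j)^*\alpha+C'j^3dd^c|t|^2\big)^u\le(1+C\theta^M)\,v_{j+1}(r+j^{-2}).$$
Since $\sum j^{-2}<\infty$, this inequality can be iterated. The exponential growth rate of $v_j$ is at most the entropy $h(\mathcal A)$. Hence $a_{M+1}/a_M\le(1+C\theta^M)e^{h(\mathcal A)}$, and therefore
$$a_M\le Ce^{h(\mathcal A)M}.\tag{2}$$
Replacing $f$ by $f^{-1}$ gives the same bound for every repeller.

Suppose that $f$ is not transitive. Then it has wandering points. The basins of the attractors form a dense open set, as do those of the repellers. So some wandering point $x$ goes from a repeller $\mathcal R$ to an attractor $\mathcal A$. Let $h$ be the smaller of their entropies.

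For small $\varepsilon$, both basic sets contain at least $ce^{hj}$ $\varepsilon$-separated orbit segments of length $j$ [Bo]. A segment in $\mathcal R$ can be joined to one in $\mathcal A$ by a pseudo-orbit of bounded length through $x$. For each $i\in[M/3,2M/3]$, shadowing thus gives $ce^{hM}$ separated orbits of length $M$ passing near $x$ at time $i$. Since $x$ is wandering, orbits with different $i$ are also separated.

Take $M=2m$. By (A3), each of these orbits contributes at least $c$ to $a_M=\int\omega_m^u\wedge\omega_{-m}^s$, on disjoint sets. So $a_M\ge cMe^{hM}$, contradicting (2). ∎

## 4. Invariant pseudoeffective classes

**Proposition 3.** *Every $f$-invariant pseudoeffective class in $H^{1,1}(X,\mathbb R)$ is zero.*

*Proof.* The positive currents in the class form a compact convex set, so one of them is invariant. Write it as $\beta+dd^c\psi$, with $\beta$ smooth and $\psi\le0$. Then $\psi\circ f=\psi+v$ for a smooth function $v$.

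Let $\bar v$ be the mean of $v$ over the orbit of a periodic point $p$. The set where the Lelong number of $\psi$ is less than $\varepsilon$ is open and nonempty, so it contains some $x\in W^s(p)$. For large $m$, the ball $B(x,\Lambda^{-m})$ contains a point $x'$ with $\psi(x')\ge-\varepsilon m\log\Lambda$. This point follows $x$ for time $m$, so
$$0\ge\psi(f^mx')\ge-\varepsilon m\log\Lambda+m\bar v-O(1).$$
Thus $\bar v\le0$. The same argument for $f^{-1}$ gives $\bar v=0$.

By the smooth Livšic theorem [LMM], a smooth function with zero periodic sums is the coboundary of a smooth function. After changing $\beta$, we may therefore assume that both $\beta$ and $\psi$ are invariant. Then $\beta$ vanishes on $E^s$ and on $E^u$.

On the unstable leaf through a maximum point of $\psi$, the function $\psi$ is plurisubharmonic, hence constant. This leaf is dense and $\psi$ is upper semicontinuous, so $\psi$ is constant. Now $\beta$ is semipositive and vanishes on two complementary subbundles. Hence $\beta=0$. ∎

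## 5. The Green current

We recall the usual construction (see [DS]). Let $\lambda$ be the spectral radius of $f^*$ on $H^{1,1}$. By (A1), $\lambda>1$. By Perron–Frobenius, $\lambda$ has a nonzero nef eigenclass $[\beta]$. Write $\lambda^{-1}f^*\beta=\beta+dd^cv$ with $\beta,v$ smooth, and set
$$S=\beta+dd^c\sum_{j\ge0}\lambda^{-j}v\circ f^j.$$
Then $f^*S=\lambda S$, and the local potentials $G$ of $S$ are Hölder continuous. If $\beta+dd^c\psi\ge0$, then (1) gives $\lambda^{-m}(f^m)^*(\beta+dd^c\psi)\to S$. So $S\ge0$. The identity $S=\lambda^{-m}(f^m)^*S$ shows that $G$ is pluriharmonic on stable plaques.

The same telescoping, applied to a basis of $H^{1,1}$, shows that $\omega_m$ has local potentials of size $O(m^C\lambda^m)$.

Let $k\ge1$ be the largest integer with $[S]^k\ne0$. By nefness and (A1),
$$\lambda^{m(u+1)}[S]^{u+1}[\omega]^{s-1}\le C\int\omega_m^{u+1}\wedge\omega^{s-1}\le Ca_m\le Cm^C\lambda^{mu}.$$
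So the positive current $S^{u+1}$ vanishes, and $k\le u$. Put $q=u-k$.

**Lemma 4.** *Let $h:P\to P'$ be a stable holonomy from an unstable plaque onto a transversal. There are diffeomorphisms $h_m$, defined on any given relatively compact subset of $P$ for large $m$, such that for every smooth function $a$ on $P$ and every test $2q$-form $\psi$ on $P'$,*
$$\int_PaS^k\wedge h_m^*\psi\longrightarrow\int_{P'}(a\circ h^{-1})S^k\wedge\psi .$$

*Proof.* Define $f^mh_m(x)$ to be the point nearest to $f^m(x)$ on the piece of $f^m(P')$ through $f^mh(x)$. Then $h_m\to h$ locally uniformly.

Use (A3) to cover the support of $\psi$ by *cells* $B\subset P'$ of bounded overlap, each identified with $\mathbb B^u$ by $t\circ f^m$. Identify the corresponding cells of $P$ with $\mathbb B^u$ in the same way. In these coordinates, $h_m=\mathrm{id}+O(\theta^m)$ in the $C^3$ norm. The currents $\lambda^mS|_P$ and $\lambda^mS|_{P'}$ have uniformly bounded potentials, which differ by $O(\theta^m)$.

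Choose a partition of unity $\chi_B$, supported in the half-cells and uniformly $C^2$ in the cell coordinates. Put
$$\psi_B=\chi_B\,(a\circ h_m^{-1})\,\psi,\qquad b_B=\int_B\omega_m^k\wedge\omega^q.$$
Let $\iota:\mathbb B^u\to B$ be the parametrization. The number $b_B$ is comparable to the squared $L^2$ norm of the $q\times q$ minors of $D\iota$. These minors are holomorphic. By the Cauchy estimates, the $(q,q)$-part of $\iota^*\psi_B$ has $C^2$ norm at most $Cb_B$. The other parts have $C^0$ norm at most $Cb_B$, because pointwise
$$\|\textstyle\bigwedge^{q+i}D\iota\|\,\|\bigwedge^{q-i}D\iota\|\le\|\bigwedge^qD\iota\|^2.$$
Those other parts pair to zero with $S^k$. After pullback by $h_m$, they acquire a $(q,q)$-part of size $O(\theta^mb_B)$.

The Chern–Levine–Nirenberg inequalities now give
$$\Big|\int_PS^k\wedge h_m^*\psi_B-\int_{P'}S^k\wedge\psi_B\Big|\le C\theta^m\lambda^{-km}b_B.$$
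Applied to the potentials of $\omega_m$, they also give $\sum_Bb_B\le Cm^C\lambda^{km}$. The total error tends to zero. ∎

A *foliated plaque* is an open subset $P\cong\Sigma\times\mathbb B^q$ of an unstable leaf, where $\Sigma\subset\mathbb C^k$ is a ball, such that
$$S|_P=\pi^*\bar S,\qquad \bar S=dd^c\bar G,$$
for the projection $\pi:P\to\Sigma$. The images $f^m(P)$, $m\in\mathbb Z$, are again foliated plaques. If $k=u$, every plaque is foliated.

**Corollary 5.**

*(a) The restriction of $S^k$ to any unstable plaque is nonzero.*

*(b) Stable holonomies between open subsets of foliated plaques locally send fibres to fibres.*

*Proof.* (a) Suppose that $S^k|_P=0$. By invariance, (A5) and continuity of the potentials, $S^k$ vanishes on all unstable plaques. By Lemma 4 it vanishes on all transversals. Slice by local linear projections to $\mathbb C^s$ whose fibres are transversals. The pulled-back volume forms span the $(s,s)$-forms, so $S^k\wedge\omega^s=0$. This contradicts $S^k\ne0$.

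(b) If $a$ is a function of $\pi$, then $aS^k|_P$ is closed. By Lemma 4, so is $(a\circ h^{-1})S^k|_{P'}$. The current $S^k|_{P'}$ is the integral of the fibres of $P'$ against a measure, which has full support by (a). So $a\circ h^{-1}$ is locally constant on almost every fibre, and by continuity on every fibre. The same holds with $P$ and $P'$ exchanged. ∎

## 6. Existence of a foliated plaque

**Proposition 6.** *If $H^2(X,\mathcal O_X)=0$, there is a foliated plaque.*

*Proof.* **Step 1: nonvanishing.** The manifold $X$ is projective, and line bundles span $H^{1,1}(X,\mathbb R)$. Choose ample line bundles $L_m$ with $c_1(L_m)-\lambda^m[S]$ bounded, and a very ample $H$. Put $d=n-k$. Since $[S]^{k+1}=0$, Riemann–Roch gives, for a positive integer $b$,
$$\chi(K_X+L_m-bH)=\lambda^{km}\Big(\frac{(-b)^d}{k!\,d!}[S]^kH^d+O(b^{d-1})\Big)+O_b(\lambda^{(k-1)m}).$$

Fix a flag of smooth complete intersections $Z$ of members of $|H|$, starting with $X$. Write $h^j(Z,b)=h^j(Z,K_Z+L_m-bH)$. If $Z'\subset Z$ is the next member, adjunction gives
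$$h^j(Z,b)\le h^j(Z,b-1)+h^{j-1}(Z',b).$$
Kodaira vanishing and Riemann–Roch give $h^j(Z,0)=0$ for $j>0$, and $h^0(Z,b)\le h^0(Z,0)\le C\lambda^{km}$. By induction, $h^j(X,b)\le Cb^j\lambda^{km}$ for $j<d$.

Fix $b$ large and put $M_m=L_m-bH$. The degrees $j<d$ cannot account for the Euler characteristic. So there is $p\le k$ such that
$$H^{n-p}(X,K_X+M_m)\ne0$$
for infinitely many $m$.

**Step 2: rescaling.** The bundle $M_m$ has a continuous metric with curvature $\lambda^mS+\beta_m$, where the $\beta_m$ form a bounded family of smooth forms. By Richberg's theorem, we can approximate its weight within $1/m$ by a smooth one whose curvature $\Theta_m$ satisfies $\Theta_m+C\omega\ge0$.

Give $X$ the metric $\Omega=\omega_m+\omega_{-m}$. Write a nonzero harmonic $M_m$-valued $(n,n-p)$-form as $\eta_m\wedge\Omega^{n-p}$, with $\eta_m$ of type $(p,0)$. The Bochner formula [DPS, §2] states that, for a dimensional constant $c>0$,
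$$\|\bar\partial\eta_m\|^2+c\int\Theta_m\wedge i^{p^2}\eta_m\wedge\bar\eta_m\wedge\Omega^{n-p-1}=0.$$
Since $\omega\le C\theta^m\Omega$, we obtain
$$\|\bar\partial\eta_m\|^2+\int(\Theta_m+C\omega)\wedge i^{p^2}\eta_m\wedge\bar\eta_m\wedge\Omega^{n-p-1}\le C\theta^m\|\eta_m\|^2.\tag{3}$$

Cover $X$ by half-size Bowen boxes whose full boxes have bounded overlap. Both integrands on the left of (3) are nonnegative. By the pigeonhole principle, we can choose one box and normalize $\eta_m$ so that:

* its norm on the half-box is $1$;
* its norm on the full box is at most $C$;
* the left side of (3), taken over the full box, is $O(\theta^m)$.

Pass to a subsequence along which the charts containing the $f^m$-images of these boxes converge. By (A3), suitable weights of $M_m$, and plurisubharmonic potentials $\varphi_m$ of $\Theta_m+C\omega$, converge uniformly in the box coordinates to $G(0,t)$. This is a potential of $S$ on an unstable plaque. By ellipticity of $\bar\partial$, a subsequence of $\eta_m$ converges in $W^{1,2}_{\rm loc}$ to a nonzero holomorphic $p$-form $\eta$.

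For bounded subharmonic $\varphi$ and compactly supported $a$, one has $\int|a|^2\Delta\varphi\le C\|a\|^2_{W^{1,2}}$, with $C$ depending only on $\sup|\varphi|$. This follows by integrating $|a|^2\Delta e^\varphi$ by parts. Apply it to $\varphi_m$ and cutoffs of $\eta_m-\eta$. We can then pass to the limit and get
$$\eta\wedge\bar\eta\wedge S_\infty=0,\qquad S_\infty:=dd^cG(0,t)\ \text{ on }\mathbb B^s\times\mathbb B^u.$$

**Step 3: the foliation.** Where $\eta\ne0$, the covectors $\ell$ with $\ell\wedge\eta=0$ form a space of dimension at most $p\le k$. On some open set these spaces form a holomorphic subbundle. Since $S_\infty\ge0$, every holomorphic vector field $\xi$ annihilating this subbundle satisfies $i_\xi S_\infty=0$.

The holomorphic vector fields with $i_\xi S_\infty=0$ include the $\partial/\partial z_i$. They are closed under brackets, because $S_\infty$ is closed. Near a point where their span has maximal dimension, they define a holomorphic foliation of codimension at most $k$, and $S_\infty$ is pulled back from its local leaf space. The codimension equals $k$ by Corollary 5(a). Restricting to a slice $z=\text{const}$ gives a foliated plaque. ∎

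In §§7–9 we assume that a foliated plaque $P=\Sigma\times\mathbb B^q$ exists. Its coordinates are $(y,w)$, and we shrink it when convenient.

## 7. An inequality for discs

**Lemma 7.** *There are $C,b>0$ with the following property. If $\Delta:\mathbb D\to\Sigma$ is holomorphic and $\bar G\circ\Delta$ is uniformly within $\varepsilon$ of a harmonic function, then $|\Delta'(0)|\le C\varepsilon^b$.*

*Proof.* We first show that, for large $M$,
$$[S]^k[\omega]^q[\omega_{-M}]^s\ge ca_M.\tag{4}$$
Cover $X$ by finitely many half-size charts, and slice the charts into transversals $P_z$. Up to constants, $a_M$ is at most the sum of the integrals $\int\mathrm{vol}\,f^M(\frac12P_z)\,dz$. The left side of (4) is at least the sum of the integrals $\int\big(\int_{f^M(P_z)}S^k\wedge\omega^q\big)dz$. By (A3), Corollary 5(a) and compactness, $S^k\wedge\omega^q$ has mass at least $c$ on each ball of a fixed radius in $f^M(P_z)$. This proves (4).

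Apply Lemma 1 with $p=q+1$ and a Kähler form $\alpha\in R[S]+[\omega]+[\omega_{-M}]$, where $R\ge1$. Here $n-p=s+k-1$. By (4) and (A1),
$$\int\alpha^n\ge cR^ka_M,\qquad \int\alpha^{n-p}\wedge\omega^p\le(CR^{k-1}+C_R\theta^M)a_M .$$
Fix $R$, and then $M$, so large that $\tau_0>3^p$ and $\omega_{-M}\le\omega$ on $E^u$. Take $\tau=3^p$. On $P$ we can write
$$\Omega_j=\omega_j+\omega_{j-M}+dd^c\Phi_j,\qquad|\Phi_j-R\lambda^j\bar G(y)|\le Cj,$$
with $\Phi_j$ smooth. By the arithmetic–geometric mean inequality, the $\omega_j$-trace of $dd^c\Phi_j$ on every $p$-plane tangent to $P$ is at least $p$. By (A1), the Levi form of
$$\Psi_j=\Phi_j-c\theta^{-j}\big(|y-\Delta(0)|^2+|w|^2\big)$$
still has positive trace on these planes.

Let $\rho=|\Delta'(0)|>0$. On the disc $D$ of radius $c\rho$, the map $\Delta$ is an immersion, and $|\Delta-\Delta(0)|\ge c'\rho^2$ on $\partial D$. Let $\mathcal H$ be the harmonic function approximating $\bar G\circ\Delta$. The function $\Psi_j(\Delta(\cdot),w)-R\lambda^j\mathcal H$ has no local maximum on the $p$-dimensional domain $D\times\frac12\mathbb B^q$. Comparing its value at the centre with its boundary values gives
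$$\theta^{-j}\rho^4\le C(j+\lambda^j\varepsilon).$$
For small $\varepsilon$, choose $j$ with $\lambda^j\varepsilon\asymp1$. For $\varepsilon$ bounded below, the Cauchy estimate suffices. ∎

## 8. A holomorphic first integral of the stable foliation

Near $P$, let $g$ be the projection to $P$ along stable plaques, followed by $\pi$.

**Proposition 8.** *Near some point of $P$, the map $g$ is holomorphic and $S=g^*\bar S$.*

*Proof.* **Step 1: choice of the point.** Since $\bar S^k\ne0$, on some ball $\bar G$ differs from the maximal plurisubharmonic function with the same boundary values. Approximate the latter uniformly by a smooth strictly plurisubharmonic function $\varphi$. Then $\bar G-\varphi$ has an interior minimum, which we take as $y=0$. Subtracting a pluriharmonic polynomial from $\bar G$ gives, near $0$,
$$\bar G(0)=0,\qquad\bar G(y)\ge c|y|^2.\tag{5}$$

Extend $(y,w)$ to coordinates $(z,y,w)$ on $X$ with $P=\{z=0\}$, and put $\zeta=(z,w)$. Choose the potential $G$ with $G|_P=\bar G\circ\pi$. We work in a small neighbourhood $U$ of the origin that has local product structure and is thin in the stable direction.

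**Step 2: the fibres of $g$ are complex manifolds.** Let $W$ be an unstable plaque in $U$. Suppose first that $W\subset f^m(P)$ for some $m$. By Corollary 5(b), the fibres of $g|_W$ are the leaves of a holomorphic foliation, and $G$ is pluriharmonic on them. They are parametrized discs $C^0$-close to the discs $\{y\}\times\mathbb B^q$. So their projections to a smaller $w$-ball are proper of degree one, and they are graphs over $w$.

Let $\pi_W:W\to\mathbb C^k$ assign to each graph its $y$-coordinate at $w=0$. Then $(\pi_W,w)$ is a holomorphic chart of $W$. By (A5), continuity of the stable holonomies and Montel's theorem, these conclusions hold for every $W$, and $\pi_W$ depends continuously on $W$. The limiting maps $(\pi_W,w)$ are charts because they are holomorphic and injective.

Thus $F^u=\ker d\pi_W$ and $F=E^s\oplus F^u$ are continuous complex subbundles on $U$. Two nearby points of $L_y=g^{-1}(y)$ are joined by a stable arc and an arc tangent to $F^u$, of total length comparable to their distance. Hence the secant directions of $L_y$ converge to $F$. As $L_y$ is a topological manifold of the corresponding dimension, it is a $C^1$ manifold tangent to $F$. It is therefore a complex submanifold.

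After shrinking, $L_y$ is a holomorphic graph $\zeta\mapsto\phi_\zeta(y)$. The maps $\phi_\zeta$ are homeomorphisms onto their images, and $\phi_{(0,w)}=\mathrm{id}$.

We shall use Journé's lemma [Jo] in the following form.

> **(J)** A continuous function on $L_y$ that is pluriharmonic on the stable plaques and on the sets $L_y\cap W$ is smooth.

Indeed, the Cauchy estimates make it uniformly smooth along these two transverse foliations. They also bound its gradient locally by its sup norm.

Apply (J) to $G$. Its Levi form on $L_y$ is semipositive and vanishes on $E^s$ and on $F^u$. So $G$ is pluriharmonic on $L_y$.

**Step 3: the transverse Jacobian.** We claim that $\phi_\zeta$ and its inverse are absolutely continuous, and that the Jacobian $J(\zeta,y)$ of $\phi_\zeta$ satisfies
$$\zeta\mapsto\log J(\zeta,y)\ \text{ is pluriharmonic for almost every }y.\tag{6}$$

*(i) Between unstable plaques.* Write $\pi_W=\bar h_W\circ g$ on $W$. For nearby plaques $W,W'$, in the charts above, the stable holonomy maps $A\times\mathbb B_r$ into $\bar h_{W'}\bar h_W^{-1}(A)\times\mathbb B_{r+o(1)}$. The analogous inclusion holds for its inverse. By (A4), $\bar h_{W'}\bar h_W^{-1}$ distorts Lebesgue measure by a factor $1+o(1)$, uniformly as $W'\to W$. Consequently $\bar h_W$ has a Jacobian $\rho_W$, and $W\mapsto\log\rho_W$ is bounded and continuous with values in $L^\infty$.

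*(ii) Along stable plaques.* Call $y$ *typical* if a dense set of points $x\in\pi^{-1}(y)$ have dense forward orbits. Almost every $y$ is typical. Take such an $x$, and times $m\to\infty$ at which $f^m(x)$ is close to the origin.

By Corollary 5(b), $f^m$ sends fibres of $g$ near the stable plaque of $x$ to fibres of $g$. Let $x'$ lie on this stable plaque and on the unstable plaque $W$. Near $y$, the map $\bar h_W$ is a composition of three maps:

1. the holomorphic map induced by $f^m|_P$;
2. the map in (i) between the unstable plaques of $f^m(x)$ and $f^m(x')$;
3. the inverse of the holomorphic map induced by $f^m|_W$.

The middle map distorts measure by $1+o(1)$ as $m\to\infty$. So $\rho_W$ has an essential limit at $y$. We denote it by $\rho_W(y)$; it is continuous in $W$ by (i).

Identify $TX/F$ with $TW/F^u$, and define a continuous metric on the holomorphic line bundle $\det(TX/F)|_{L_y}$ by
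$$\|\xi\|^2=|d\pi_W(\xi)|^2/\rho_W(y).$$
This metric is flat on each $L_y\cap W$. Let $e=\partial_{y_1}\wedge\dots\wedge\partial_{y_k}$, a holomorphic frame along each fibre of $g$. The factorization above, and the continuity of $|d\pi_W(e)|$, give
$$\|e(x')\|^2=\lim_m c_m\,\big|Df^m(e(x'))/e(f^mx')\big|^2,$$
uniformly on the stable plaque of $x$, with $c_m$ independent of $x'$. The quotient is holomorphic in $x'$. So the metric is flat on this stable plaque, and by density on all stable plaques of $L_y$.

*(iii) On coordinate slices.* Let $x'=(\zeta,\phi_\zeta(y))\in W$. Project the slice $\{\zeta\}\times\mathbb C^k$ to $W\cap\{w=w(x')\}$ along the fibres of $g$. This local homeomorphism fixes $x'$. Since $F$ is continuous, it is differentiable at $x'$, with derivative the projection along $F_{x'}$.

Consider $\mathrm{Leb}(g(B))/\mathrm{Leb}(B)$ for balls $B$ in the slice shrinking to their centre $x'$. Its upper and lower limits lie in $[C^{-1},C]$ for every $y$, and both equal $\|e(x')\|^2$ for typical $y$. Differentiation of measures gives absolute continuity in both directions, and $J=\|e\|^{-2}$.

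By (J), $\log J$ is smooth in $\zeta$ for typical $y$, with gradient bounded independently of $y$. Its Levi form vanishes on $E^s$ and on $F^u$.

*(iv) The mixed terms.* For a test function $a$ we have $\int a(\phi_\zeta(y))J(\zeta,y)\,dy=\int a\,dy$. Differentiating at $z=0$, where $J=1$, gives
$$\int a\,\partial_{z_i}\log J\,dy=-\int\partial_ya\cdot\partial_{z_i}\phi\,dy .$$
The right side is holomorphic in $w$. By Morera and Fubini, $\partial_{z_i}\bar\partial_w\log J=0$ at $z=0$ for almost every $y$. Also $\partial_w\bar\partial_w\log J=0$ there. So $F^u$ lies in the kernel of the Levi form along $L_y\cap P$, and the whole Levi form vanishes there.

This Levi form is the curvature of $\|\cdot\|$, so it is independent of coordinates. For any other plaque $W$, repeat the computation in coordinates with $W=\{z=0\}$ and $y|_W=\pi_W$. Taking a countable dense family of plaques $W$ proves (6).

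**Step 4: holomorphicity.** We use the optimal Ohsawa–Takegoshi theorem [Bł, GZ]. It states that if $B$ is a ball and $\varphi$ is plurisubharmonic on $\mathbb D_r\times B$, then every holomorphic function $a$ on $\{0\}\times B$ with finite weighted norm has a holomorphic extension $\tilde a$ with
$$\frac1{\pi r^2}\int_{\mathbb D_r\times B}|\tilde a|^2e^{-\varphi}\le\int_{\{0\}\times B}|a|^2e^{-\varphi}.\tag{7}$$
The idea that near-equality in (7) forces flatness comes from the theory of direct images; see [HPS].

By (5), there are balls $K\Subset B'\Subset B$ centred at $0$, and $c>0$, such that for all $\zeta_0$ near $0$,
$$G(\zeta_0,\cdot)\le c\ \text{ on }K,\qquad G(\zeta_0,\cdot)\ge2c\ \text{ on }B\setminus B'.$$
Fix $\zeta_0$ and a coordinate line through it, with parameter $\sigma\in\mathbb D_r$. Over this line, write the fibre of $g$ through $(\zeta_0,y)$ as $\ell_y(\sigma)$, and put $v(y)=\ell_y'(0)$. For small $r$, the discs with $y\in B'$ stay in $B$.

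Take $\varphi=RG$. By Step 2 and (6), for almost every $y$ there is a holomorphic function $b_y$ with
$$|e^{b_y(\sigma)}|^2=e^{-RG(\sigma,\ell_y(\sigma))}\,\mathrm{Jac}\big(y\mapsto\ell_y(\sigma)\big).$$
For $a\in\{1,y_1,\dots,y_k\}$, put $\Psi_y(\sigma)=\tilde a(\sigma,\ell_y(\sigma))e^{b_y(\sigma)}$. Changing variables in (7) and expanding $\Psi_y$ in a power series gives
$$\int_{B'}\Big(|\Psi_y(0)|^2+\frac{r^2}2|\Psi_y'(0)|^2\Big)dy\le\int_B|a|^2e^{-RG}dy .$$
Since $|\Psi_y(0)|^2=|a|^2e^{-RG}$, we get $\int_{B'}|\Psi'_y(0)|^2dy\le Ce^{-2cR}$. Hence, at $\sigma=0$,
$$\big\|\partial_\sigma\tilde a+v(a)+a\,b_y'(0)\big\|^2_{L^2(K)}\le Ce^{-cR}.$$
Combine the cases $a=y_i$ and $a=1$ to eliminate $b_y'(0)$:
$$\big\|v_i+\partial_\sigma\tilde y_i-y_i\,\partial_\sigma\tilde1\big\|^2_{L^2(K)}\le Ce^{-cR}.$$
Letting $R\to\infty$ exhibits $v_i$ as an $L^2(K)$ limit of holomorphic functions. So it is holomorphic on $K$.

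Thus, near the origin, $\phi$ solves a system $\partial_\zeta\phi=v(\zeta,\phi)$ whose right side is continuous, and holomorphic in the second variable. Integrating along segments from $\zeta=0$ shows that $\phi_\zeta(y)$ is holomorphic in $y$. So $g$ is a holomorphic submersion. The positive closed current $S$ vanishes on its fibres, and is therefore a pullback by $g$. Restriction to $P$ gives $S=g^*\bar S$. ∎

## 9. The global foliation and its conormal class

Shrink $P$ so that Proposition 8 holds near $\bar P$. A germ $g:(X,x)\to\Sigma$ is *admissible* if it is obtained by projecting to $P$ along stable paths, of any length, and then applying $\pi$. Every point has admissible germs, because stable leaves are dense.

**Lemma 9.** *Admissible germs are holomorphic and satisfy $S=g^*\bar S$.*

*Proof.* In a chart as in (A2), let $a$ be a bounded function that is holomorphic on stable plaques and on some neighbourhood of $\{z=0\}$. Let $T_j$ be its Taylor polynomial in $z$ of degree $j$; its coefficients are holomorphic in $t$. We claim that
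$$|a-T_j|\le C_j\|a\|_\infty|z|^{j+1}\qquad(|t|\le\tfrac12,\ |z|\le c_j),\tag{8}$$
with constants independent of that neighbourhood.

Suppose that the coefficients of $T_j$ are bounded by $C_j\|a\|_\infty$ on a ball in $t$, as is true for $j=0$. On each stable plaque, $a-T_j$ is bounded and holomorphic, and vanishes to order $j+1$ at $z=0$. Its leading term is $T_{j+1}-T_j$, with coefficients evaluated at the foot of the plaque. The Schwarz lemma gives (8). The Cauchy estimates on the plaque bound $T_{j+1}$ on a slightly smaller ball. This proves the claim by induction.

Let $g$ be admissible near $x$, and let $x_0\in P$ be the projection of $x$. For large $m$, in the chart at $f^m(x_0)$, let $g_m$ be constant on stable plaques and equal to $\pi\circ f^{-m}$ on $\{z=0\}$. It is bounded, and holomorphic near $\{z=0\}$ by Proposition 8. On $B(x,\Lambda^{-m})$ we have $g=g_m\circ f^m$, and the image of this ball lies in $|z|\le C\theta^m$.

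Choose $j$ with $\theta^j\le\Lambda^{-3}$. By (8), $g$ is within $O(\rho^3)$ of a holomorphic map on the ball of radius $\rho=\Lambda^{-m}$, locally uniformly in its centre $x$. Mollifying at scale $\rho$ and letting $m\to\infty$ gives $\bar\partial g=0$.

In the same chart, let $G$ be a uniformly bounded potential of $S$. The function $\lambda^{-m}G-\bar G\circ g_m$ is uniformly bounded. It is pluriharmonic on stable plaques and near $\{z=0\}$. On a slightly smaller box, it is therefore the real part of a uniformly bounded function to which (8) applies. The same mollification argument gives $S-g^*\bar S=0$. ∎

By Corollary 5(b), two admissible germs at one point satisfy $g'=\gamma\circ g$ for a local homeomorphism $\gamma$ of $\Sigma$. Continue this identity along the stable path defining $g$, until $g$ restricts to $\pi$. Lemma 9 then shows that $\gamma$ is biholomorphic and that $\gamma^*\bar S=\bar S$.

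The admissible germs are topological submersions. They define a topological foliation with dense leaves, whose holonomy pseudogroup $\Gamma$ on $\Sigma$ is generated by these maps $\gamma$. The cocycle $d\gamma\circ g$ defines a holomorphic vector bundle $N$ of rank $k$ on $X$. The differentials $dg$ define a holomorphic map $TX\to N$. It is surjective near $P$, hence generically surjective.

If $g$ is admissible at $x$ and $g'$ at $f(x)$, the same argument with the foliated plaque $f^{-1}(P)$ gives $g'\circ f=\gamma\circ g$ with $\gamma$ biholomorphic. Hence $f^*N\cong N$.

Fix a ball $\Sigma'\Subset\Sigma$ centred at $0$.

**Lemma 10.** *There is $r_0>0$ such that every germ in $\Gamma$ with source and target in $\Sigma'$ extends, as an element of $\Gamma$, to the $r_0$-ball about its source. These extensions have uniformly bounded derivatives.*

*Proof.* Cut a leafwise path defining the germ by a fixed finite foliation atlas of $X$. This writes the germ as $\gamma_\ell\circ\dots\circ\gamma_1$, where each $\gamma_i\in\Gamma$ is defined on the $2\delta$-ball about its source $y_{i-1}$. The number $\delta>0$ is independent of the germ. Put $H_i=\gamma_i\circ\dots\circ\gamma_1$, $H_0=\mathrm{id}$, and $y_\ell=H_\ell(y_0)$.

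For $\rho\le\delta$, let $D(\rho)$ be the set of $y$ whose successive images satisfy $|H_i(y)-y_i|<\rho$ for all $i$. Put
$$M(\rho)=\sup_{D(\rho)}\max_i\|dH_i\|\in[1,\infty).$$
If $y\in D(\rho)$ and $\rho+\eta\le\delta$, the ball about $y$ of radius $r=\eta/M(\rho+\eta)$ lies in $D(\rho+\eta)$. On this ball, $\bar G\circ H_i-\bar G$ is pluriharmonic. Since $\bar G$ is Hölder, $\bar G\circ H_i$ is within a fixed positive power of $r$, up to a constant, of a pluriharmonic function.

Lemma 7, applied on complex lines through $y$, gives $r\|dH_i(y)\|\le Cr^b$ for a fixed $b\in(0,1)$. Thus
$$M(\rho)\le C\eta^{b-1}M(\rho+\eta)^{1-b}.$$
Iterate with $\rho_j=\delta(1-2^{-j})$. Since $M(\delta)<\infty$, we obtain
$$\log M(\delta/2)\le C\sum_{j\ge1}j(1-b)^{j-1}.$$
This bound is independent of the germ. The ball about $y_0$ of radius $\delta/(2M(\delta/2))$ lies in $D(\delta/2)$, which proves the lemma. ∎

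**Proposition 11.** *If there is a foliated plaque, then there is a holomorphic vector bundle $N$ of rank $k$, with $0<k<n$, and a generically surjective map $TX\to N$, such that $c_1(N^*)$ is pseudoeffective.*

*Proof.* Only pseudoeffectivity remains to be proved. For $y\in\Sigma'$, set
$$\varphi(y)=\sup\big\{\log|\det d\gamma(y)|^2-A|\gamma(y)|^2:\ \gamma\in\Gamma,\ \gamma(y)\in\Sigma'\big\}.$$
By Lemma 10, applied also to inverses, the logarithms are uniformly bounded. All orbits of $\Gamma$ are dense. So, for $A$ large, only germs with $\gamma(y)\in\frac12\Sigma'$ matter.

By Lemma 10 again, these germs remain competitors on balls of a fixed radius. Locally, $\varphi$ is therefore the supremum of an equi-Lipschitz family of functions with Levi forms bounded below. Thus $\varphi$ is continuous and $dd^c\varphi\ge-Cdd^c|y|^2$.

By construction, $\varphi=\varphi\circ\gamma+\log|\det d\gamma|^2$ for all $\gamma\in\Gamma|_{\Sigma'}$. So $e^\varphi$ defines a continuous metric on $\det N$. The currents $g^*dd^c\varphi$ glue to a closed current $T\in c_1(N^*)$.

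Since $dg$ vanishes on $E^s$, we have $T\ge-\sigma$ for a continuous semipositive form $\sigma$ vanishing on $E^s$. The class $c_1(N^*)$ is invariant, so it contains the currents
$$(f^{-m})^*T\ge-(f^{-m})^*\sigma\ge-C\theta^m\omega .$$
Letting $m\to\infty$ proves that it is pseudoeffective. ∎

## 10. Proof of the theorem

**Step 1: three excluded cases.** Suppose that $X$ is rationally connected, or simply connected with holonomy $SU(n)$, $n\ge3$. Then $H^2(X,\mathcal O_X)=0$, and Proposition 6 gives a foliated plaque.

Suppose instead that $X$ is irreducible hyperkähler. Then $f$ multiplies the symplectic form by a number of modulus one. So $E^s$ and $E^u$ are isotropic, and $u=n/2$. By the Fujiki relation, a nonzero nef class has nonzero $(n/2)$-th power. Hence $k=u$, and every plaque is foliated.

Proposition 11 therefore applies in all three cases.

In the rationally connected case, every point lies on a rational curve on which $TX$ is ample. Choose a point where $TX\to N$ is surjective and where a positive current in $c_1(N^*)$ has finite potential. On such a curve, ampleness gives $\deg N>0$, whereas the current gives $\deg N\le0$. This is a contradiction.

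In the other two cases, the Ricci-flat metric has irreducible holonomy, so $\Omega_X^1$ is stable of degree zero. But $N^*\subset\Omega_X^1$ has intermediate rank and nonnegative degree. This is again a contradiction.

So no positive-dimensional manifold of these three types has an Anosov automorphism.

**Step 2: $X$ is not uniruled.** Otherwise, the rational quotient [Cam] restricts to a smooth proper fibration on a dense Zariski-open set $X^0$. Its fibres are rationally connected projective manifolds of positive dimension. Its vertical distribution $V$ is canonical, so it is preserved by every iterate of $f$ wherever it is defined.

At a periodic point of $X^0$, invariance gives
$$V=(V\cap E^s)\oplus(V\cap E^u).$$
This is a closed condition and periodic points are dense, so it holds on all of $X^0$. An iterate of $f$ then restricts to an Anosov automorphism of the fibre through a periodic point. This contradicts Step 1.

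**Step 3: conclusion.** A compact Kähler manifold that is not uniruled has pseudoeffective canonical class. This is [BDPP] in the projective case and [Ou, Theorem 1.1] in general. The canonical class is invariant, so Proposition 3 gives $c_1(X)=0$ in $H^2(X,\mathbb R)$.

By the Beauville–Bogomolov theorem, a finite étale cover of $X$ is a product of a torus with simply connected irreducible Calabi–Yau and hyperkähler manifolds. An iterate of $f$ lifts to this cover, and a further iterate acts factor by factor [Be]. It is Anosov on each factor. By Step 1, only the torus occurs.

Thus $X=\mathbb C^n/\Pi$ for a Bieberbach group $\Pi$. The translation lattice of $\Pi$ is characteristic, so $f$ itself lifts to the corresponding torus. Every automorphism of a complex torus is affine, and the Anosov property excludes eigenvalues of modulus one. ∎

## References

[BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).

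[Be] A. Beauville, *Variétés kählériennes dont la première classe de Chern est nulle*, J. Differential Geom. 18 (1983); *Some remarks on Kähler manifolds with $c_1=0$*, Progr. Math. 39 (1983).

[Bł] Z. Błocki, *Suita conjecture and the Ohsawa–Takegoshi extension theorem*, Invent. Math. 193 (2013).

[Bo] R. Bowen, *Equilibrium states and the ergodic theory of Anosov diffeomorphisms*, Lecture Notes in Math. 470 (1975); *Some systems with unique equilibrium states*, Math. Systems Theory 8 (1974).

[Cam] F. Campana, *Connexité rationnelle des variétés de Fano*, Ann. Sci. École Norm. Sup. 25 (1992); *Orbifolds, special varieties and classification theory*, and its appendix, Ann. Inst. Fourier 54 (2004).

[Can] S. Cantat, *Difféomorphismes holomorphes Anosov*, Comment. Math. Helv. 79 (2004).

[CF] S. Cantat, C. Favre, *Symétries birationnelles des surfaces feuilletées*, J. Reine Angew. Math. 561 (2003).

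[DPS] J.-P. Demailly, T. Peternell, M. Schneider, *Pseudo-effective line bundles on compact Kähler manifolds*, Internat. J. Math. 12 (2001).

[DS] T.-C. Dinh, N. Sibony, *Green currents for holomorphic automorphisms of compact Kähler manifolds*, J. Amer. Math. Soc. 18 (2005).

[Gh] É. Ghys, *Holomorphic Anosov systems*, Invent. Math. 119 (1995).

[GZ] Q. Guan, X. Zhou, *A solution of an $L^2$ extension problem with an optimal estimate and applications*, Ann. of Math. 181 (2015).

[HPS] C. Hacon, M. Popa, C. Schnell, *Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and Păun*, Contemp. Math. 712 (2018).

[Jo] J.-L. Journé, *A regularity lemma for functions of several variables*, Rev. Mat. Iberoamericana 4 (1988).

[KH] A. Katok, B. Hasselblatt, *Introduction to the modern theory of dynamical systems*, Cambridge Univ. Press, 1995.

[LMM] R. de la Llave, J. M. Marco, R. Moriyón, *Canonical perturbation theory of Anosov systems and regularity results for the Livšic cohomology equation*, Ann. of Math. 123 (1986).

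[Ou] W. Ou, *A characterization of uniruled compact Kähler manifolds*, arXiv:2501.18088.

[Po] D. Popovici, *Sufficient bigness criterion for differences of two nef classes*, Math. Ann. 364 (2016).

[Z1] J. Zhang, *Codimension-one holomorphic Anosov diffeomorphisms*, arXiv:2609.37695.

[Z2] J. Zhang, *Invariant complex structures for affine automorphisms: a cocycle viewpoint*, arXiv:2606.17794.
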